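\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Ell}{{\rm Ell}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cv}{\overline{cv}}
\newcommand{\CV}{\overline{CV}}

\begin{document}
\title[Asymptotic dimension]{On the asymptotic dimension of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We stratify the boundary of Outer space and use the strata to show that for
$n\geq 2$ the asymptotic dimension of $\Out(F_n)$ equals its virtual
cohomological dimension $2n-3$.
\end{abstract}

\maketitle

\section{Introduction}

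The \emph{outer automorphism group} $\Out(F_n)$ of the free group with basis
$a_1,\dots,a_n$, $n\geq 2$, acts properly and cocompactly on a contractible
complex of dimension $2n-3$, the \emph{spine of Outer space} \cite{CV86}. The
automorphisms $a_i\mapsto a_1a_i$ and $a_i\mapsto a_ia_1$ $(i\geq 2)$ generate a
subgroup $\Z^{2n-2}$ of $\Aut(F_n)$, with image $\Z^{2n-3}$ in $\Out(F_n)$. So
the virtual cohomological dimension is $\vcd\Out(F_n)=2n-3$.

Let $G$ be a countable group. Throughout, $E$ denotes a finite symmetric subset
containing $1$, and $\gamma,\gamma'\in G$ are \emph{$E$-adjacent} if
$\gamma^{-1}\gamma'\in E$. A subset of $G$ is \emph{$(m,E,D)$-colourable} if it
can be coloured with $m$ colours so that every monochromatic $E$-connected set
has at most $D$ elements. The \emph{asymptotic dimension} $\asdim G$ is the
least $d$ such that for every $E$, the group is $(d+1,E,D)$-colourable for some
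$D$. It is monotone under inclusion, unchanged by passage to finite index, and
subadditive in extensions \cite{DS06}.

Bestvina, Bromberg and Fujiwara \cite{BBF15} proved that mapping class groups
have finite asymptotic dimension. A bound quadratic in the complexity is given
in \cite{BHS17}, and \cite{BB19} asks how the true value compares with the
virtual cohomological dimension. For $\Out(F_n)$, Bestvina, Guirardel and Horbez
\cite{BGH22} established boundary amenability, which is weaker than finite
asymptotic dimension, and Bestvina, Horbez and Wade \cite{BHW20} bounded the
topological dimension of the boundary of the free factor graph. In this article
we determine the exact value.

\begin{theorem}\label{main}
For all $n\geq 2$ we have
\[\asdim\Out(F_n)=2n-3\quad\text{and}\quad\asdim\Aut(F_n)=2n-2.\]
\end{theorem}

Dranishnikov \cite{Dr09} showed that a finite asymptotic dimension is detected
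by bounded \emph{integral} cochains, and that for metric spaces it can exceed
the dimension detected by ordinary coarse cohomology. We isolate a condition
which excludes this for groups.

Let $G$ be finitely generated, with a word metric, and let $M$ be a
$\Z G$-module with generators $x_1,\dots,x_b$. Consider formal sums
$\theta=\sum\theta_{\gamma,i}\gamma x_i$ with real coefficients and arbitrary
support in $G$. A \emph{relation} is a finite integral formal sum which vanishes
in $M$.

\begin{defi}
The module $M$ is \emph{roundable} if for every $\epsilon>0$ there are $r>0$ and
relations $\rho_1,\dots,\rho_l$ such that every formal sum can be written as
\[\theta=\theta_{\rm int}+\theta_{\rm sm}+\sum c_{\gamma,j}\gamma\rho_j.\]
Here $\theta_{\rm int}$ is integral, $\|\theta_{\rm sm}\|_\infty\leq\epsilon$,
the $c_{\gamma,j}$ are real, and $\theta_{\rm int},\theta_{\rm sm},c$ are
supported in the $r$-neighborhood of the support of $\theta$.
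\end{defi}

\begin{theorem}\label{criterion}
Let $G$ be a virtually torsion free group of type $FP_\infty$ with
$\asdim G<\infty$ and $\vcd G\leq d$, where $d\geq 2$. If $H^d(G;\Z G)$ is
roundable, then $\asdim G\leq d$.
\end{theorem}

The heart of the article is the following statement.

\begin{theorem}\label{round}
For $n\geq 3$ the module $H^{2n-3}(\Out(F_n);\Z\Out(F_n))$ is roundable.
\end{theorem}

Our starting point is the work of Hamenst\"adt \cite{H25}. She identifies the
minimal and maximal geodesic laminations on a surface with the boundary of a
quasi-tree, using that on this stratum the combinatorics of carrying train
tracks is locally constant. She suggests that the graphs attached to this and
other strata are useful for the geometry of the mapping class group. Related
stratifications appear in \cite{BB19,BHW20}.

We divide $\Out(F_n)$ according to the stratum of trees near which a group
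element sees a fixed basepoint. Away from the free arational trees, the group
has dimension at most $2n-3$, and cochains are rounded on a nerve. Near a free
arational tree, a bounded cochain can be spread out until it is small. For this
we use an explicit primitive, built from the tree spanned by the $2n$ ends of a
basis.

To apply Theorem \ref{criterion} we need to know beforehand that
$\asdim\Out(F_n)$ is finite. We know of no published proof, so one is included
as a preliminary step. It gives no useful bound.

Section \ref{rounding} contains the proof of Theorem \ref{criterion}, and
Section \ref{colourings} collects union lemmas. Sections \ref{strata} and
\ref{primitives} treat the two parts of the group described above. They are
combined in Section \ref{dimension}.

\section{Roundable modules}\label{rounding}

We write $\delta$ for coboundary operators.

\begin{lemma}\label{formal}
Roundability does not depend on the generators. It passes to quotients, to
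extensions, and to modules induced from finitely generated subgroups. It is
unchanged by restriction to a subgroup of finite index.
\end{lemma}
\begin{proof}
A redundant generator can be eliminated from every formal sum by translates of
one relation. This preserves integrality, enlarges supports by a bounded amount
and multiplies norms by at most a bounded factor. The first statement follows.
A quotient has more relations. In an induced module we round on each coset
separately. For a subgroup of finite index, the translates of the $x_i$ by coset
representatives are generators with the same formal sums.

Let $0\to M'\to M\to M''\to 0$ be exact, and generate $M$ by generators of $M'$
and lifts of generators of $M''$. First round the second set of coordinates in
$M''$. Each of the finitely many relations used becomes a relation of $M$ after
adding a finite combination of generators of $M'$. The remaining error is a
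formal sum in the generators of $M'$, supported near the original support. Round
it in $M'$.
\end{proof}

\begin{lemma}\label{normal}
Let $N\lhd G$ be a nontrivial finitely generated free group or a closed
hyperbolic surface group, and let $G/N$ be virtually of type $FP$. Then $G$ is
virtually of type $FP$, and $H^{\vcd G}(G;\Z G)$ is roundable.
\end{lemma}
\begin{proof}
Let $N$ be free. Orient the edges of its Cayley tree away from an end, and give
them integer levels by a Busemann function. The module $H^1(N;\Z N)$ is
generated by the edges, and each edge equals the sum of its successors. Let $Q$
be the operator on formal sums which performs this replacement. As every edge
has exactly one predecessor, $Q$ does not increase the sup norm.

Given $m$, apply $Q$ fewer than $m$ times to each term of a formal sum to move
it to the levels divisible by $m$. Up to an integral sum, the result $\theta'$
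has norm at most one. It is equivalent to $\frac1m\sum_{j<m}Q^j\theta'$, whose
summands have disjoint supports. So $H^1(N;\Z N)$ is roundable. For a surface
group, $H^2(N;\Z N)=\Z$ is a quotient of the module induced from $H^1(C;\Z C)$,
where $C$ is an orientation preserving infinite cyclic subgroup. It is roundable
as well.

Now we may assume that $G/N$ is of type $FP$. Let $a,b$ be the cohomological
dimensions of $N,G/N$. The top cohomology of $G$ is
$H^b(G/N;H^a(N;\Z G))$. This is a quotient of a finite sum of copies of
$H^a(N;\Z G)$, which is induced from $H^a(N;\Z N)$.
\end{proof}

\begin{proposition}\label{factor}
Let $H<\Out(F_n)$ be the stabilizer of the conjugacy class of a nontrivial
proper free factor $A$. Then $H$ is of type $FP_\infty$, and
$H^{2n-3}(H;\Z H)$ is roundable.
\end{proposition}
\begin{proof}
The group $H$ acts cocompactly on the spine of Outer space relative to $A$,
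which is contractible \cite{GL07}. A vertex is a marked graph of groups with one
vertex group $A$ and all other groups trivial. Collapsing separating edges is an
equivariant deformation retraction, so we only use graphs without such edges.

Let $k$ be the rank of $A$. A $p$-simplex $\sigma$ is a chain of collapses. In
its largest graph, let $v\geq 2$ be the valence of the special vertex. The graph
has first Betti number $n-k$, and its other vertices have valence at least
three. There are thus at most $2(n-k)-v$ of them, and $p\leq 2(n-k)-v$.

The stabilizer $H_\sigma$ is commensurable to $A^{v-1}\rtimes\Aut(A)$
\cite{Le05}. Lemma \ref{normal} applies to this group, and its virtual
cohomological dimension is $v+2k-3$. Hence $H$ is of type $FP_\infty$, and
$p+\vcd H_\sigma\leq 2n-3$. In the equivariant spectral sequence \cite{Br82}
\[E_1^{p,q}=\bigoplus_{\text{orbits of $p$-simplices}}H^q(H_\sigma;\Z H)
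\ \Longrightarrow\ H^{p+q}(H;\Z H)\]
the terms with $p+q>2n-3$ vanish, and those with $p+q=2n-3$ are roundable. So
$H^{2n-3}(H;\Z H)$ is an iterated extension of quotients of roundable modules.
\end{proof}

We turn to Theorem \ref{criterion} and may assume that $G$ is torsion free. Let
$P_*$ be a finite projective resolution of $\Z$ of length $d$, and let
$B_j=\Z[G^{j+1}]$ be the standard resolution. Fix equivariant chain maps
$f:B_*\to P_*$, $g:P_*\to B_*$ and an equivariant homotopy $h$ from $gf$ to the
identity. A $j$-cochain is any real function on $G^{j+1}$. Every cocycle
satisfies
\begin{equation}\label{homotopy}
\theta=\delta h^*\theta+f^*g^*\theta,
\end{equation}
and the last term vanishes if $j>d$. There are finitely many orbits of tuples of
diameter at most $r$. On such tuples, $f$ and $h$ have bounded norm and bounded
displacement.

\begin{lemma}\label{bar}
For $j\geq d$ and $r>0$ there is $r'$ with the following property. Every
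$j$-cocycle $\theta$ is the sum of an integral cocycle and a cocycle $\theta'$
such that for each tuple $x$ of diameter at most $r$, we have
$|\theta'(x)|\leq j+2$, and $\theta'(x)=0$ if $\theta$ vanishes on all tuples in
the $r'$-neighborhood of $x$.
\end{lemma}
\begin{proof}
Let $j=d$. Choose $p_i\in P_d$ and $x_i\in{\rm Hom}_G(P_d,\Z G)$ with
$p=\sum x_i(p)p_i$ for all $p$. The $x_i$ generate $H^d(G;\Z G)$. Interpret
$\gamma x_i$ as the functional giving the coefficient of $\gamma$ in $x_i(p)$.
Then $g^*\theta=\sum\theta(\gamma g(p_i))\,\gamma x_i$.

Rounding gives $g^*\theta=\theta_{\rm int}+\theta_{\rm sm}+\delta y$ with
controlled supports. Choose $\epsilon=\epsilon(r)$ so that
$|f^*\theta_{\rm sm}|\leq 1$ on tuples of diameter at most $r$. Let $u$ be the
fractional part of $h^*\theta+f^*y$. By (\ref{homotopy}),
$\theta'=f^*\theta_{\rm sm}+\delta u$ is as required. For $j>d$ the same works
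with $\theta_{\rm sm}=y=0$.
\end{proof}

The use of obstruction theory with bounded cochains in the next proof is due to
Dranishnikov \cite[Section 3]{Dr09}.

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume that $\asdim G\leq N$ for some $N>d$. We show $\asdim G\leq N-1$, using
the usual descriptions of asymptotic dimension by covers and nerves.

Given $\epsilon>0$, there is an $\epsilon$-Lipschitz projection $p:G\to K$ to
the nerve of a uniformly bounded cover, where $\dim K\leq N$ and $K$ has the
$\ell^1$-metric. Order the vertices of $K$ and choose a point in each member of
the cover. Simplices then give tuples of diameter at most some $r$, and $x\in G$
is within $r$ of the points chosen for the carrier of $p(x)$.

Let $R$ be large compared to $r$. Choose $\chi:G\to\{0,\dots,N\}$ whose
monochromatic $5R$-components are uniformly bounded. View $\chi(x)$ as a vertex
of the standard simplex $\Delta\subset\mathbb{R}^{N+1}$. Let $q(x)\in\Delta$
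have coordinates proportional to $\max\{0,R-{\rm dist}(x,\chi^{-1}(i))\}$. The
map $q$ is $2(N+1)/R$-Lipschitz. The cochains
\[c(x_0,\dots,x_N)=\det(\chi x_0,\dots,\chi x_N),\qquad
\omega(x_0,\dots,x_N)=\det(qx_0,\dots,qx_N)\]
are cocycles. The prism formula gives $c-\omega=\delta b$, where
\[b(x_0,\dots,x_{N-1})=\sum_i\pm\det(\chi x_0,\dots,\chi x_i,qx_i,\dots,qx_{N-1}).\]
In particular $|b|\leq N$. Since $N>d$, equation (\ref{homotopy}) shows that
$\theta=h^*c-b-h^*\omega$ is a cocycle. Apply Lemma \ref{bar} and put
$\beta=b+h^*\omega+\theta'$. Then $\beta=h^*c-(\theta-\theta')$ is integral, and
$\delta\beta=c$.

On tuples of fixed diameter, $\omega\to 0$ uniformly as $R\to\infty$. So for
large $R$ we have $|\beta|\leq 2N+2$ on $K$. If $c$, $\omega$ or $b$ is nonzero
on a tuple, then every colour occurs within distance $R$ of the tuple. Hence if
$c$ or $\beta$ is nonzero on a simplex of $K$, then every colour occurs within
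distance $R+r''$ of it, where $r''$ only depends on $r$.

The colouring defines a simplicial map $K^{(N-1)}\to\partial\Delta$ with
obstruction cocycle $c$. Change it on the interior of each $(N-1)$-simplex
$\tau$ by the element $-\beta(\tau)$ of $\pi_{N-1}(\partial\Delta)=\Z$. The
result extends to a map $\Psi:K\to\partial\Delta$. We keep $\Psi=\chi$ on every
simplex for which $c$ and $\beta$ vanish on the simplex and its faces.

The local extension problems are determined by colours and by values of
$\beta$, so they belong to a finite list depending only on $N$. Fix a Lipschitz
solution for each. Then $\Psi$ is $L$-Lipschitz, with $L$ only depending on $N$.

For large $R$, the set where the $i$-th coordinate of $\Psi p$ is positive lies
in the $2R$-neighborhood of $\chi^{-1}(i)$. It therefore splits into uniformly
bounded $R$-separated pieces. These pieces cover $G$. The multiplicity is at
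most $N$ since $\Psi$ maps to $\partial\Delta$, and every open ball of radius
$1/(NL\epsilon)$ lies in a piece. As $\epsilon$ was arbitrary,
$\asdim G\leq N-1$.
\end{proof}

\section{Colourings near compact sets}\label{colourings}

Let a countable group $\Gamma$ act by homeomorphisms on a locally compact
separable metrizable space $Z$. For $z\in Z$ and $U\subset Z$ put
\[\Gamma(z,U)=\{\gamma\in\Gamma\mid\gamma^{-1}z\in U\}.\]
An open set $U$ is \emph{$(m,E)$-good} if for some $D$, all the sets
$\Gamma(z,U)$ are $(m,E,D)$-colourable. For compact $C$ let $c(C)$ be the least
$m$ such that $C$ has an $(m,E)$-good neighborhood for every $E$. A set is
\emph{$m$-small} if it is a countable union of compact sets with $c\leq m$.

These notions are modeled on dynamic asymptotic dimension \cite{GWY17}. The next
lemma is the saturation argument of Bell and Dranishnikov \cite{BD01}.

\begin{lemma}\label{merge}
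Let $Y=Y'\cup Y''\subset\Gamma$, with $Y'$ being $(m,E,D)$-colourable. Call two
points of $Y''$ close if an $E$-path in $Y$ of length at most $D+1$ joins them.
Assume that $Y''$ has an $m$-colouring whose monochromatic components for this
relation have at most $D'$ elements. Then $Y$ is $(m,E,D+D'|E|^D)$-colourable.
\end{lemma}
\begin{proof}
Use the first colouring on $Y'$ and the second elsewhere. Let $Q$ be a
monochromatic $E$-component not contained in $Y'$. An embedded path in $Q$ has
at most $D$ consecutive points in $Y'$. Hence $|Q\setminus Y'|\leq D'$ and
$Q\subset(Q\setminus Y')E^D$.
\end{proof}

\begin{lemma}\label{union}
Let $\Lambda$ be $m$-small and let $C$ be compact.
\begin{enumerate}
\item For each $E$, an increasing sequence of $(m,E)$-good sets covers
$\Lambda$. In particular, $c(C)\leq m$ if $C\subset\Lambda$.
\item If $c\leq m'$ for all compact subsets of $C\setminus\Lambda$, then
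$c(C)\leq m+m'$.
\item Let $H<\Gamma$ satisfy $\asdim H<m$. If $y,\gamma y\in C\setminus\Lambda$
implies $\gamma\in H$, then $c(C)\leq m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Lambda=\bigcup C_j$ with $c(C_j)\leq m$. Suppose that $U_j$ is
$(m,E)$-good with constant $D_j$. Let $U_{j+1}$ be its union with an
$(m,E^{D_j+1})$-good neighborhood of $C_{j+1}$. This set is $(m,E)$-good by
Lemma \ref{merge}, which shows (1).

The compact set $Y=C\setminus\bigcup U_j$ lies in $C\setminus\Lambda$. For any
open $V\supset Y$ there is $j$ with $C\subset V\cup U_j$. For (2), take $V$ to
be $(m',E)$-good and use disjoint sets of colours.

For (3), first fix an $(m,E\cap H,D)$-colouring of $H$ and transport it to each
left coset. Then choose the $U_j$ to be $(m,E^{D+1})$-good. Since
$\gamma Y\cap Y=\emptyset$ for $\gamma\in E\setminus H$, some open $V\supset Y$
has the same property. The $E$-components of $\Gamma(z,V)$ lie in cosets of $H$,
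so $V$ is $(m,E)$-good with the constant $D$ fixed at the start. By Lemma
\ref{merge}, $V\cup U_j$ is $(m,E)$-good.
\end{proof}

In the next two lemmas, $I$ is a countable $\Gamma$-set whose point stabilizers
have asymptotic dimension less than $m$.

\begin{lemma}\label{multiplicity}
Let $P_v$ $(v\in I)$ be $\sigma$-compact sets with $P_{\gamma v}=\gamma P_v$. If
this family has bounded multiplicity outside an $m$-small set $\Lambda$, then
$\bigcup P_v$ is $m$-small.
\end{lemma}
\begin{proof}
We show by descending induction on $j\geq 1$ that
$P_{v_1}\cap\dots\cap P_{v_j}$ is $m$-small for distinct $v_i$. For large $j$
this set lies in $\Lambda$. For the induction step, let $C$ be a compact subset
and let $\Lambda'$ be the union of all $(j+1)$-fold intersections. If
$y,\gamma y\in C\setminus\Lambda'$, then $\gamma$ preserves $\{v_1,\dots,v_j\}$.
Apply Lemma \ref{union}(3).
\end{proof}

\begin{lemma}\label{local}
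Let $C$ be compact and let $\nu:C\to I$ have $\sigma$-compact fibres. Assume
that $\nu(\gamma y)=\gamma\nu(y)$ whenever $\gamma\in E$ and $y,\gamma y\in C$.
Then $C$ has an $(m,E)$-good neighborhood.
\end{lemma}
\begin{proof}
Write $C=\bigcup C_j$, where $C_j$ is compact and $\nu|C_j=v_j$ is constant. We
construct increasing open sets $U_j\supset C_j$ and decreasing open sets
$W_j\supset C$ so that $U_j\cap W_j$ is $(m,E)$-good. This suffices, since
$C\subset U_j$ for large $j$.

Start with $U_0=\emptyset$, $W_0=Z$. Let $D$ be the constant for $U_j\cap W_j$.
There are open sets $U\supset C_{j+1}$ and $C\subset W_{j+1}\subset W_j$ with
the following property. If $y_0,\dots,y_l\in W_{j+1}$, where $l\leq D+1$,
$y_i=\gamma_iy_{i-1}$, $\gamma_i\in E$ and $y_0,y_l\in U$, then
$\gamma_l\cdots\gamma_1$ fixes $v_{j+1}$. Otherwise, shrinking the neighborhoods
and passing to a limit would give a violating chain in $C$ with endpoints in
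$C_{j+1}$, contrary to the assumption on $\nu$.

Let $H$ be the stabilizer of $v_{j+1}$. Colour $\Gamma(z,U\cap W_{j+1})$ coset
by coset, using an $m$-colouring of $H$ with bounded
$(E^{D+1}\cap H)$-components. By Lemma \ref{merge} we can take
$U_{j+1}=U_j\cup U$.
\end{proof}

\section{Strata of very small trees}\label{strata}

From now on let $n\geq 3$ and $d=2n-3$. Let $\cv$ be the space of nontrivial
minimal very small actions of $F_n$ on real trees. We identify a tree $T$ with
its length function $\ell_T$, and $\Out(F_n)$ acts by
$\ell_{\gamma T}(w)=\ell_T(\gamma^{-1}w)$. The projectivization $\CV$ is
compact, see \cite{Ho17}.

Given a basis, let $W$ consist of the $a_i$ and the $a_ia_j$, and put
$\|T\|=\sum_{w\in W}\ell_T(w)$. This is positive by Serre's lemma. By
compactness, for $z\in\cv$ the function
\[h(\gamma)=\log\|\gamma^{-1}z\|\]
is Lipschitz for the word metric on $\Out(F_n)$.

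We use the following facts. If $T_j\to T$ and $p\in T$, then there are
$p_j\in T_j$ with ${\rm dist}(p_j,gp_j)\to{\rm dist}(p,gp)$ for all $g$
\cite{Pa89}. By \cite{GaL95}, a tree in $\cv$ has at most $2n-2$ orbits of
branch points, and
\begin{equation}\label{index}
\sum_{[p]\in T/F_n}\bigl(2\,{\rm rk}\,{\rm Stab}(p)+v(p)-2\bigr)\leq 2n-2,
\end{equation}
where $v(p)$ counts the ${\rm Stab}(p)$-orbits of directions at $p$ with trivial
stabilizer.

An \emph{edge} of $T$ is a maximal open arc without branch points. Call $T$
\emph{dense} if it has no edge. A dense tree has dense orbits and trivial arc
stabilizers. In general, collapsing the complement of the edges gives a very
small simplicial tree (\cite{Le94}, see also \cite[Section 2.1]{BGH22}). Its
quotient graph has at most $2n-2$ vertices and first Betti number at most $n$,
so $T$ has at most $3n$ orbits of edges. Each orbit is dual to a one-edge very
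small splitting of $F_n$. There are countably many such splittings.

\begin{lemma}\label{edges}
The set $P_S$ of trees with an edge dual to the splitting $S$ is
$\sigma$-compact.
\end{lemma}
\begin{proof}
It suffices to show that $T\in P_S$ if and only if $\ell_T=\ell'+t\ell_S$ for
some $t>0$ and $\ell'\in\cv\cup\{0\}$. If $T\in P_S$, shorten the edge.
Conversely, such an equation gives an equivariant alignment preserving map
$T\to S$ \cite[Theorem A.10]{GL17}. No component of the complement of a point in
$T$ is collapsed, since it contains a translate of every segment. So branch
points map to branch points, and the preimage of an open edge of $S$ lies in an
edge of $T$.
\end{proof}

Let $\Ell(T)$ be the set of elements which are elliptic in $T$. For dense $T$,
define the \emph{height} as the sum of $2\,{\rm rk}\,{\rm Stab}(p)-1$ over the
orbits of points with nontrivial stabilizer. It only depends on $\Ell(T)$. By
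(\ref{index}) it is at most $2n-2$, and only countably many sets $\Ell(T)$
occur.

If $T,T'$ are dense and $\Ell(T)\subsetneq\Ell(T')$, then $T$ has smaller
height. Namely, each nontrivial point stabilizer of $T$ lies in a unique point
stabilizer $B$ of $T'$. If $B$ is not elliptic in $T$, apply (\ref{index}) to
its minimal subtree. This shows that the subgroups of $B$ contribute at most
$2\,{\rm rk}\,B-2$ to the height of $T$. Note also that
$\Ell(T)\supset\mathcal{E}$ is a closed condition on $T$, for any set
$\mathcal{E}$.

\begin{lemma}\label{overlap}
Let $J$ be a nondegenerate compact arc in a dense tree. For $t>0$, only finitely
many $g\in F_n$ satisfy $|J\cap gJ|>t$. Some hyperbolic $g$ satisfies
$|J\cap gJ|>0$.
\end{lemma}
\begin{proof}
Suppose that $|J\cap g_jJ|>t$ for distinct $g_j$. After passing to a
subsequence, a fixed subarc $J'\subset J$ lies in every $g_jJ$, and the maps
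$g_j^{-1}:J'\to J$ converge. For a large $k$ and all $j>k$, the element
$g_kg_j^{-1}$ shifts the middle part of $J'$ along $J'$ by less than $|J'|/100$.
Since arc stabilizers are trivial, these elements are hyperbolic, and they
commute because their commutators fix an arc. But a cyclic group contains only
finitely many hyperbolic elements of bounded translation length.

Orient $J$. It contains infinitely many branch points, and by (\ref{index})
there are finitely many orbits of directions at branch points. So some $g$ maps
the forward direction at one interior point of $J$ to the forward direction at
another. This element is hyperbolic.
\end{proof}

The induction over free factor systems in the next proof follows \cite{BGH22}.

\begin{proposition}\label{finite}
$\asdim\Out(F_n)<\infty$.
\end{proposition}
\begin{proof}
We use induction on $n$; in rank at most two the group is virtually free. For a
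proper, possibly empty, free factor system $\mathcal{F}$, let
$\Gamma_{\mathcal F}$ consist of the outer automorphisms which restrict to a
conjugation on each factor. We show that $\Gamma=\Gamma_{\mathcal F}$ has finite
asymptotic dimension, assuming this for all larger proper systems. The case
$\mathcal{F}=\emptyset$ is the proposition. Elements conjugate into a factor of
$\mathcal F$ are called peripheral.

\emph{Step 1: Stabilizers.} There is a common bound $q$ for the asymptotic
dimension of the stabilizers in $\Gamma$ of one-edge free splittings and of
nonperipheral conjugacy classes $[w]\neq[1]$.

The former are virtually contained in $\Aut(A)\times\Aut(B)$ or in
$A\rtimes\Aut(A)$, with $A,B$ of smaller rank \cite{Le05}. For the latter, let
$\mathcal F'$ be the smallest free factor system carrying $\mathcal F$ and $w$.
If it is proper, then the stabilizer of $[w]$ virtually maps to a product of
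groups $\Out(F_k)$, $k<n$, with kernel in $\Gamma_{\mathcal F'}$. There are
finitely many $\Out(F_n)$-orbits of free factor systems, so the bound is
uniform.

Otherwise $F_n$ is freely indecomposable relative to a finite set of classes
fixed by the stabilizer: take $w$, and for each factor a basis and its pairwise
products. The group fixing such a set is virtually an extension of a product of
mapping class groups, of surfaces with total Euler characteristic at least
$1-n$, by a finitely generated abelian group \cite[Section 4]{GL15}. The abelian
group has rank at most $d$. Now use \cite{BBF15}, passing to orientation covers
if necessary.

\emph{Step 2: Reductions.} Let $Z\subset\cv$ consist of the trees in which each
nontrivial peripheral element fixes exactly one point. This is a nonempty
$\Gamma$-invariant cone, and it is closed \cite[Section 2]{Ho17}.

It suffices to find $m$ with $c(C)\leq m$ for all compact $C\subset Z$. Indeed,
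fix $z\in Z$ and $E$, and let $\lambda>0$ bound the change of $h$ between
$E$-adjacent points. Put $C=\{T\in Z\mid 0\leq\log\|T\|\leq\lambda\}$. Each slab
$\{j\lambda\leq h<(j+1)\lambda\}$ lies in $\Gamma(z',C)$ for a multiple $z'$ of
$z$. Using different colours on even and odd slabs gives $\asdim\Gamma<2m$.

A splitting dual to an edge of a tree in $Z$ is free or has nonperipheral cyclic
edge group. By Step 1 and Lemmas \ref{multiplicity} and \ref{edges}, the trees
in $Z$ with an edge form a $(q+1)$-small set. By Lemma \ref{union}(2) we may
assume that $C$ consists of dense trees. Applying parts (1) and (2) of that
lemma once for each value of the height, we may assume that
$\Ell(T)=\mathcal E$ is constant on $C$.

\emph{Step 3: Labels.} A pair $(a,b)$ of elements with disjoint characteristic
sets in $T$ \emph{marks} the point of the first set which is closest to the
second. This is defined for an open set of trees, and distances between marked
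points are continuous. Namely, the projection of a point $p$ to the
characteristic set of $a$ lies on $[p,ap]$, at distance
$({\rm dist}(p,ap)-\ell_T(a))/2$ from $p$, and marked points arise by two such
projections.

If $\mathcal E\neq\{1\}$, a \emph{label} consists of two such pairs
$(a,b),(a',b')$ with $1\neq a\in\mathcal E$. It is defined at $T$ if they mark
distinct points $u,u'$. Its \emph{arc} is $[u,u']$, and its \emph{germ} is the
direction of this arc at $u$. If $\mathcal E=\{1\}$, a label consists of three
pairs. It is defined at $T$ if they mark the endpoints of a nondegenerate
tripod. Its arc is the first leg, oriented away from the center, and its germ is
the ordered triple of directions at the center.

Two labels are \emph{equivalent} at $T$ if their germs lie in one $F_n$-orbit.
This is an open condition on $C$. In the first case, $\mathcal E$ decides
whether $g$ maps one initial point to the other, and equality of directions
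means that a Gromov product is positive. In the second case, equality of germs
means that three Gromov products at the first center are positive.

By (\ref{index}), the number of equivalence classes at $T$ is positive and
bounded in terms of $n$. The set where given labels are defined and pairwise
inequivalent is locally closed, hence $\sigma$-compact. Apply Lemma \ref{union}
once for each possible number of classes. We may then assume that fixed labels
$\alpha_1,\dots,\alpha_k$ represent the classes, each once, at every $T\in C$.

\emph{Step 4: A canonical set of conjugacy classes.} Fix $E$, and represent its
elements by automorphisms. If $\gamma\in E$ and $T,\gamma T\in C$, then at
$\gamma T$ the labels $\gamma\alpha_i$ are equivalent to the $\alpha_i$ in some
order. So suitable translates of their arcs share initial segments. By openness
and compactness, the lengths of these segments have a lower bound $t>0$.

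Let $J_i(T)$ be the initial segment of length $t$ of the arc of $\alpha_i$. The
natural isometry $T\to\gamma T$ maps the orbits of the $J_i(T)$ to the orbits of
the $J_i(\gamma T)$. Let $l$ be the least positive integer such that
$|J_i(T)\cap gJ_i(T)|>1/l$ for some $i$ and some $g\notin\mathcal E$. Let
$\nu(T)$ be the set of conjugacy classes of all such $g$. By Lemma \ref{overlap}
this is a nonempty finite set of nonperipheral classes, and
$\nu(\gamma T)=\gamma\nu(T)$.

Prescribing $l$ and the finite set of pairs $(i,g)$ is a locally closed
condition. So the fibres of $\nu$ are $\sigma$-compact. Step 1 and Lemma
\ref{local} give $c(C)\leq q+1$.
\end{proof}

A dense tree is \emph{free arational} if the action is free and every proper
free factor acts discretely on its minimal subtree.

\begin{proposition}\label{reducible}
For every subgroup $\Gamma<\Out(F_n)$ acting on $\CV$, the complement of the set
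of free arational trees is $(d+1)$-small.
\end{proposition}
\begin{proof}
By Theorem \ref{criterion} and Propositions \ref{factor} and \ref{finite}, the
stabilizer of the class of a nontrivial proper free factor has asymptotic
dimension at most $d$.

\smallskip\noindent
{\bf Claim:} If $T\in\cv$ is not free, then the stabilizer $H$ of $\Ell(T)$
satisfies $\asdim H\leq d$.

\smallskip\noindent
\emph{Proof of the claim:} A subgroup of $\Out(F_n)$ virtually fixes the class
of a nontrivial proper free factor or contains a fully irreducible element
$\phi$ \cite{Ho16}. We need only consider the second case. The trees $\phi^jT$
converge projectively to one of the two fixed trees of $\phi$ \cite{LL03}, and
all of $\Ell(T)$ is elliptic in the limit.

These fixed trees are free unless $\phi$ is a pseudo-Anosov class of a possibly
nonorientable surface $\Sigma$ with one puncture. In that case their elliptic
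elements are the conjugates of powers of the loop around the puncture
\cite{BH92,CH12}. So $H$ preserves this loop up to conjugacy and inversion, and
it lies in the extended mapping class group of $\Sigma$ \cite{ZVC80}. As
$n\geq 3$, Lemma \ref{normal} applies to the Birman exact sequence of this
group; the quotient is virtually of type $FP$ \cite{Iv87}. Theorem
\ref{criterion} gives the claim. \hfill$\blacksquare$

\smallskip
We now apply Lemma \ref{multiplicity} repeatedly with $m=d+1$, each time letting
$\Lambda$ be the union of the sets already treated. First take the sets $P_S$.
Their multiplicity is at most $3n$, and the claim applies to the stabilizer of
$S$.

Next, for $k=2n-2,\dots,1$, take the closed sets $\{\Ell(T)\supset\mathcal E\}$,
where $\mathcal E$ comes from a dense tree of height $k$. Outside $\Lambda$ they
are disjoint. After this step only free dense trees remain.

For these we use \emph{currents}, the invariant Radon measures on unordered
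pairs of distinct points of $\partial F_n$. The space of currents is
projectively compact. There is a continuous pairing
$\langle T,\mu\rangle\geq 0$, linear in $\mu$, whose value on the counting
current of $w$ is $\ell_T(w)$ \cite{KL09}. Call $\mu\neq 0$ \emph{dual} to $T$
if $\langle T,\mu\rangle=0$. A free dense tree has at most $3n-5$ projective
classes of ergodic dual currents \cite{CH16}.

For a proper free factor $A$, let $P_A$ be the closed set of trees with a dual
current supported on the translates of pairs in $\partial A$. This current can
be chosen ergodic, by the Krein--Milman theorem. A tree lies in $P_A$ if and
only if $A$ does not act freely and discretely.

For $k=1,\dots,n-1$ take the sets $P_A$ with $A$ of rank $k$. If one ergodic
current serves for two nonconjugate such factors $A,A'$, then it serves for some
intersection $A\cap gA'g^{-1}$, which is a free factor of smaller rank. So the
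multiplicity outside $\Lambda$ is at most $3n-5$. The trees which remain after
the last step are the free arational ones.
\end{proof}

\section{Primitives and the ends of a basis}\label{primitives}

Let $X$ be the spine of reduced Outer space \cite{CV86}. A vertex is a free
simplicial tree with edges of length one, whose quotient graph has no separating
edge and no vertex of valence at most two. A simplex $\sigma$ is a chain of
forest collapses, and we denote its largest tree by $R_\sigma$. The complex $X$
is contractible, of dimension $d$. Let $\Gamma<\Out(F_n)$ be torsion free and of
finite index.

Fix an oriented $d$-simplex $e$, with dual cochain $e^*$. Its smallest tree
$\rho$ is the Cayley tree of a basis $a_1,\dots,a_n$. We use this basis to
define $W$, $\|\cdot\|$, $h$, and the cyclic word length $|w|$.

If all $a_i$ are hyperbolic in $T\in\cv$, then the $2n$ symbols
$a_i^{\pm\infty}$ define distinct ends of $T$. Their convex hull consists of a
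finite tree $Q(T)$, spanned by the branch points of the hull, and $2n$ rays. A
\emph{split} is a partition of the symbols into two sets with at least two
elements each. The tree $T$ \emph{displays} a split if the convex hulls of the
two sets are disjoint.

Let $\mathbb T$ be the finite complex whose vertices are the splits and whose
simplices are given by the inner edges of trees with these $2n$ leaves. Its
dimension is $2n-4=d-1$.

\begin{lemma}\label{core}
If $Q(T)$ is a point, then $T$ is $\rho$ with some edge lengths. Every vertex
$T$ of $X$ satisfies $\min_i\ell_T(a_i)\leq{\rm length}(Q(T))+1$.
\end{lemma}
\begin{proof}
Assume that $\ell_T(a_i)>{\rm length}(Q(T))$ for all $i$. Let $q_i^\pm$ be the
point where the ray to $a_i^{\pm\infty}$ leaves $Q(T)$. Then $a_iq_i^-$ lies on
the ray to $a_i^{+\infty}$, beyond $q_i^+$. Attach to $Q(T)$ an edge from
$q_i^+$ to $q_i^-$ of length $\ell_T(a_i)-{\rm dist}(q_i^-,q_i^+)$, for each
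$i$. The universal cover of this graph maps equivariantly and locally
injectively to $T$, and hence isomorphically. If $T$ is a vertex of $X$, then
the attached edges have length one. Both statements follow.
\end{proof}

\begin{lemma}\label{primitive}
For each split $s$ there are a bounded real $(d-1)$-cochain $\eta$ on $X$ with
$\delta\eta=e^*$ and a number $B$ such that the following holds for all
$(d-1)$-simplices $\sigma$ not containing $\rho$.
\begin{enumerate}
\item If $R_\sigma$ displays $s$, then $\eta(\sigma)=0$.
\item If $\ell_{R_\sigma}(a_i)\geq M\geq 2$ for all $i$, then
$|\eta(\sigma)|\leq B/\log M$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a vertex $T\neq\rho$ and a split $t$, let $l_t(T)$ be the number of edges of
$T$ which induce $t$. By Lemma \ref{core} these numbers do not all vanish. Let
$\Phi(T)\in\mathbb T$ have barycentric coordinates proportional to
\[\log(1+l_t(T)).\]
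A split displayed by a vertex of $\sigma$ is displayed by $R_\sigma$. So $\Phi$
extends linearly to the subcomplex $X'$ spanned by the vertices other than
$\rho$.

A vertex of the link of $\rho$ arises by blowing up the vertex of the rose to a
tree, and this tree is $Q(T)$. Hence $\Phi$ identifies the link with the
barycentric subdivision of a subcomplex of $\mathbb T$. Write $e=\rho*e'$, and
let $\tau$ be the top simplex of $\mathbb T$ containing $\Phi(e')$. As the star
of $s$ is contractible, $\tau^*$ is cohomologous to a cocycle $\alpha$ which
vanishes on this star.

Define $\eta$ on $X'$ by integrating $\alpha$. That is, if $\Phi(\sigma)$ lies
in the top simplex $\tau'$, then $\eta(\sigma)$ is $\alpha(\tau')$ times the
determinant of the barycentric coordinates of the images of the $d$ vertices of
$\sigma$. This is a bounded cocycle representing $\Phi^*[\alpha]$. With suitable
orientations, its restriction to the link is cohomologous to $e'^*$. So it
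extends over the finitely many simplices containing $\rho$ in such a way that
$\delta\eta=e^*$. Property (1) holds by the choice of $\alpha$.

A geodesic crosses at most $2n-3$ consecutive edges of a collapsed forest. So if
$T'$ is a collapse of $T$, then
\[1+l_t(T')\leq 1+l_t(T)\leq 2n\,(1+l_t(T')).\]
Thus the unnormalized coordinates of the vertices of $\sigma$ differ by at most
$\log 2n$. In case (2), their sum for $R_\sigma$ is at least $\log M$ by Lemma
\ref{core}. So $\Phi(\sigma)$ has diameter $O(1/\log M)$. Since $d\geq 2$, the
determinant obeys the same bound.
\end{proof}

The next inequality is of the kind used for lines of minima in \cite{H14}.

\begin{lemma}\label{fill}
Every free arational tree has an open neighborhood $V\subset\CV$ for which there
are a split $s$ and $0<\kappa<1$ with
\begin{equation}\label{filling}
\frac{\ell_T(w)}{\|T\|}+\frac{\ell_R(w)}{\|R\|}\geq\kappa|w|
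\end{equation}
for all $T\in V$, all vertices $R$ of $X$ not displaying $s$, and all
$w\in F_n$.
\end{lemma}
\begin{proof}
By Lemma \ref{core}, the given tree $T_0$ displays some split $s$. We use the
unique duality theorem of Bestvina--Reynolds and Hamenst\"adt \cite{BR15,H12},
in the form stated in \cite[Theorem 3]{GH19}. If $R\in\cv$ shares a dual current
with the free arational tree $T_0$, then the completions of $R$ and $T_0$,
together with their ends, are equivariantly homeomorphic in the observers'
topology. Such a homeomorphism preserves arcs. So the $a_i$ are hyperbolic in
$R$, and $R$ displays $s$.

These two properties are open in $R$. Indeed, the Gromov products of the $2n$
ends at a point $p$ equal those of the points $a_i^{\pm j}p$ for one large $j$,
and the same $j$ works in nearby pointed trees.

Let $Y\subset\CV$ be the closure of the set of vertices not displaying $s$. We
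have shown that $\langle T_0,\mu\rangle+\langle R,\mu\rangle>0$ for all $R\in Y$
and $\mu\neq 0$. The lemma follows from continuity of the pairing and
compactness of $Y$ and of the currents with $\langle\rho,\mu\rangle=1$.
\end{proof}

\begin{proposition}\label{spread}
Let $V$ be as in Lemma \ref{fill} and let $z\in\cv$. For $\epsilon>0$ there is
$r>0$ such that for each cochain
$\theta=\sum_{\gamma\in\Gamma(z,V)}t_\gamma\,\gamma e^*$ with
$|t_\gamma|\leq 1$, there is a real cochain $u$, supported within distance $r$
of the support of $\theta$, with $\|\theta-\delta u\|_\infty\leq\epsilon$.
\end{proposition}
\begin{proof}
Let $\eta$ be the primitive belonging to the split $s$ of Lemma \ref{fill}.

\smallskip\noindent
{\bf Claim:} As $L\to\infty$, uniformly in the $(d-1)$-simplex $\sigma$,
\[\sum_{\gamma\in\Gamma(z,V),\ {\rm dist}(\gamma e,\sigma)\leq 3L}
|\eta(\gamma^{-1}\sigma)|=o(L).\]

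\noindent
\emph{Proof of the claim:} Discard the boundedly many terms with
$\gamma\rho\in\sigma$, and let $G$ index the remaining nonzero terms. Put
$R=R_\sigma$. For $\gamma'\in G$ the tree $\gamma'^{-1}R$ does not display $s$.
So (\ref{filling}) applies to $\gamma'^{-1}z$ and $\gamma'^{-1}R$. For
$\gamma\in G$ and $w\in W$, evaluate it on $\gamma'^{-1}\gamma w$ to obtain
\begin{equation}\label{compare}
\kappa\,|\gamma'^{-1}\gamma w|\leq\exp\bigl(h(\gamma)-h(\gamma')\bigr)
+\frac{\ell_{\gamma^{-1}R}(w)}{\|\gamma'^{-1}R\|}.
\end{equation}
Recall that $\|\cdot\|$ is a proper function on the vertices of $X$
\cite{CV86}.

Suppose that $|h(\gamma)-h(\gamma')|\leq 1$. By symmetry we may assume
$\|\gamma^{-1}R\|\leq\|\gamma'^{-1}R\|$. Then the right hand side of
(\ref{compare}) is at most $4$ for all $w\in W$, so $\gamma'^{-1}\gamma$ lies in
a fixed finite set. Thus $h$ maps boundedly many elements of $G$ into any unit
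interval. As $h$ is Lipschitz, $|G|\leq C_0L$ for a constant $C_0$.

Now fix $M\geq 2$. Call $\gamma'\in G$ \emph{far} if
$\|\gamma'^{-1}R\|\geq 2M/\kappa$. By properness, the number of elements which
are not far is bounded in terms of $M$. If there is a far element, choose one,
$\gamma'$, for which $h(\gamma')$ is maximal. With a number of exceptions
bounded in terms of $M$, every $\gamma\in G$ then satisfies
$h(\gamma)\leq h(\gamma')-\log(2/\kappa)$. For such $\gamma$, inequality
(\ref{compare}) with $w=a_i$ gives $\ell_{\gamma^{-1}R}(a_i)\geq M$.

By Lemma \ref{primitive}(2), the sum is at most $C(M)+C_0BL/\log M$. As $M$ was
arbitrary, the claim follows. \hfill$\blacksquare$

\smallskip
Let $\phi$ be a $1/L$-Lipschitz function on $X$ which equals one within distance
$L$ of $e$ and vanishes beyond distance $2L$. Evaluate it at barycenters, and
put $u=\sum t_\gamma\,\gamma(\phi\eta)$. On a $d$-simplex $\tau$ we have
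\[|e^*(\tau)-\delta(\phi\eta)(\tau)|\leq\frac{C_1}{L}
\sum_{\sigma\subset\partial\tau}|\eta(\sigma)|\]
for a constant $C_1$. The left hand side vanishes unless $\tau$ meets the
$2L$-neighborhood of $e$. Summing over $\gamma$ and using the claim yields
$\|\theta-\delta u\|_\infty\leq\epsilon$ for large $L$.
\end{proof}

\section{Asymptotic dimension}\label{dimension}

We now combine Propositions \ref{reducible} and \ref{spread}.

\begin{proof}[Proof of Theorem \ref{round}]
By Lemma \ref{formal} we may work with the torsion free group $\Gamma$. The
module $H^d(\Gamma;\Z\Gamma)=H^d_c(X)$ is generated by $e_1^*,\dots,e_b^*$,
where the $e_i$ represent the orbits of $d$-simplices. Coboundaries of
$(d-1)$-simplices are relations. Given $\epsilon>0$, we have to write each real
$d$-cochain $\theta$ as the sum of an integral cochain, a cochain of norm at
most $\epsilon$ and a coboundary. The cochains involved must be supported within
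a distance of the support of $\theta$ which only depends on $\epsilon$.

Fix $z\in\cv$ and $R\geq 2$ with $2(d+1)/R\leq\epsilon/2$. Let $E$ contain every
$\gamma$ with ${\rm dist}(e_i,\gamma e_j)\leq 3R$ for some $i,j$. By Proposition
\ref{reducible} and Lemma \ref{union}(1), an increasing sequence of
$(d+1,E)$-good sets covers the trees which are not free arational. Each free
arational tree has a neighborhood for which Proposition \ref{spread} holds for
all $e_i$. By compactness,
\[\CV=U\cup V_1\cup\dots\cup V_k,\]
where $U$ is $(d+1,E)$-good and the $V_j$ are such neighborhoods.

Let $X_U$ be the union of the closed simplices $\gamma e_i$ with
$\gamma\in\Gamma(z,U)$. Give each vertex of $X_U$ the colour of one such
$\gamma$. The monochromatic $3R$-components of the vertex set are uniformly
bounded. Let $K$ be the complex whose simplices are the sets of components lying
within distance $R+1$ of a common vertex of $X_U$. Such components have distinct
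colours, so $\dim K\leq d$.

Let $\pi:X_U\to K$ be the simplicial map which sends a vertex to its component.
Let $q:X_U\to K$ be linear on simplices, with coordinates at a vertex $x$
proportional to $\max\{0,R-{\rm dist}(x,\cdot)\}$. For every simplex $\sigma$,
the sets $\pi(\sigma)$ and $q(\sigma)$ lie in a common simplex of $K$, and
$q(\sigma)$ has $\ell^1$-diameter at most $\epsilon/2$.

Since $X$ is contractible and cocompact, it is uniformly acyclic. So there is a
chain map $\psi:C_*(K)\to C_*(X)$ such that $\psi\pi$ is chain homotopic to the
inclusion, where $\psi$ and the homotopy move supports by a bounded amount.

Write $\psi^*\theta=\alpha+\beta$, with $\beta$ the fractional part. Both
summands are cocycles, because $\dim K\leq d$. Define $q^*\beta$ by
determinants, as in Lemma \ref{primitive}. Then
$\|q^*\beta\|_\infty\leq\epsilon/2$, and the linear homotopy from $\pi$ to $q$
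shows that $\pi^*\beta-q^*\beta$ is a coboundary. Hence on $X_U$ we have
\[\theta=\pi^*\alpha+q^*\beta+\delta u,\]
with all terms supported within a bounded distance of the support of $\theta$.

Extend $\pi^*\alpha$, $q^*\beta$ and $u$ by zero. The difference of the two
sides is then supported on simplices $\gamma e_i$ with $\gamma^{-1}z\notin U$.
After subtracting its integral part, it is a sum of $kb$ cochains to which
Proposition \ref{spread} applies. Using that proposition with
$\epsilon/(2kb)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\Out(F_2)$ is virtually free. For $n\geq 3$, Theorems
\ref{criterion} and \ref{round} and Proposition \ref{finite} give
$\asdim\Out(F_n)\leq 2n-3$. The kernel of $\Aut(F_n)\to\Out(F_n)$ is free, so
$\asdim\Aut(F_n)\leq 2n-2$. The free abelian subgroups described in the
introduction give the opposite inequalities.
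\end{proof}

\end{document}
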